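\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ga}{\mathbb{G}_a}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Non-ample abelian and radical closures of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A field is ample if every smooth curve over it with a rational point has
infinitely many. It is a well-known open question whether the maximal abelian
extension of $\Q$ is ample. We settle the corresponding question for global
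fields of characteristic $p>0$: their maximal abelian extensions are never
ample. The proof exhibits an explicit smooth curve with exactly one abelian
point. For function fields in at least two variables, we show that one can even
close the field under all radicals of order prime to $p$ without making it
ample.

\medskip
\noindent{\em Keywords:} ample fields, large fields, abelian extensions,
radical extensions, unipotent groups.

\medskip
\noindent{\em MSC 2020:} 12E30, 11R58, 14G05, 14G17.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field. One calls $K$ {\it ample}, or {\it large}, if the
implication
\begin{equation}\label{ample}
C(K)\neq\emptyset\ \Longrightarrow\ C(K)\ \text{is infinite}
\end{equation}
holds for every smooth geometrically integral curve $C$ over $K$, affine or
projective. The notion is due to Pop \cite{Pop}. Henselian fields and pseudo
algebraically closed (PAC) fields are ample, while number fields and function
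fields are not. We refer to Bary-Soroker and Fehm \cite{BF} for a survey.

\medskip
The first open question of that survey asks whether the maximal abelian
extension $\Q^{\ab}$ of $\Q$ is ample (\cite{BF}, \S 3.1). By Pop's results, a
positive answer would imply Shafarevich's conjecture that the absolute Galois
group of $\Q^{\ab}$ is free. The question makes sense for the maximal abelian
extension $F^{\ab}$ of any global field $F$, and to our knowledge it had not
been answered for any of them. A related question asks whether every field with
divisible multiplicative group is ample (\cite{BF}, \S 6).

\medskip
Earlier negative results are of two kinds. Frey proved that $\Q^{\ab}$ is not
PAC (see \cite{FJ}, Corollary 11.5.7), and P\'al \cite{Pal} found curves with no
solvable points over certain fields. These proofs use a single valuation. Since
henselian fields are ample, such an argument cannot contradict (\ref{ample}).
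On the other hand, non-ample fields with remarkable properties were constructed
by Koenigsmann \cite{K}, Mazur and Rubin \cite{MR}, Srinivasan \cite{S}, and
Johnson and Ye \cite{JY}. There the field is built by choosing suitable
extensions one after another. For $F^{\ab}$ there is no choice to make: one curve
has to be controlled over all abelian extensions, whatever their degree and
ramification.

\medskip
We do this in characteristic $p>0$. Here is the simplest instance.

\medskip
\noindent{\bf Example.} Let $F=\F_p(t)$. The equations
$$y^p=x+tx^p,\qquad z^p=y+tx^{p^3}$$
define a smooth affine curve over $F$. We show that {\it its only point over
$F^{\ab}$ is $(0,0,0)$.}

\medskip
By a {\it function field} we mean a finitely generated extension $F$ of a field
$k$, of transcendence degree at least one. Our main result is the following
(see Theorem \ref{main}):

\medskip
\centerline{\it if $F$ is a function field of characteristic $p>0$, then
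$F^{\ab}$ is not ample.}

\medskip
\noindent In particular, the answer is negative for every global field of
positive characteristic. The conclusion also holds for the finite extensions of
$F^{\ab}$, and for its maximal pro-$p$ extension.

\medskip
In transcendence degree at least two, the part of the extension of degree prime
to $p$ need not be abelian. Let $F(p')$ be the compositum of all finite Galois
extensions of $F$ of degree prime to $p$. We prove (see Theorem \ref{main2})
that

\medskip
\centerline{\it if moreover $F/k$ has transcendence degree $\geq2$, then
$F(p')$ is not ample.}

\medskip
\noindent Thus for every prime $p$ there is a non-ample field $K$ such that
$$K^\times=K^{\times n}\quad\text{for all $n$ prime to $p$}$$
(Corollary \ref{radical}). This falls short of answering the question on
divisible multiplicative groups, since $p$-th roots are missing. Our fields are
imperfect, and the proofs depend on it. They do not decide whether the perfect
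closures of these fields, or $\Q^{\ab}$, are ample.

\medskip
The curves we use are unipotent groups, so that extensions of $p$-power degree
are disposed of by a fixed point argument. For an abelian extension of degree
prime to $p$, we show that the first coordinate of a point can only have poles
of small order. We decompose this coordinate according to the characters of the
Galois group, and multiply the components belonging to
$\chi,\chi^p,\chi^{p^2},\dots$. At each place, the poles of some of the factors
are compensated by zeros of the others. The product therefore has no pole. As it
does have a zero, we reach a contradiction.

\medskip
Section 2 collects some standard facts, and the curve is defined in Section 3.
Sections 4 and 5 give the local estimates. These are put together in Section 6,
first in degree prime to $p$ and then in general. Section 7 deals with radical
extensions.

\medskip
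That unipotent groups over function fields can have very few rational points was
observed by Rosenlicht \cite{Ro}. The forms of $\ga$ were classified by Russell
\cite{Ru}, and the first equation of the above example defines one of his groups.
Finiteness theorems over a fixed global field are due to Oesterl\'e (\cite{O},
Chapter VI) for wound unipotent groups of small dimension, and to Voloch
\cite{V} for curves whose genus drops under inseparable extension. Bounding
poles by differentiating the equation is a classical device in this subject.
Summing valuations over the Frobenius orbit of a character is familiar from
Stickelberger's theorem on Gauss sums.

\section{Notation and basic facts}

Throughout, $p$ is a prime number and the ground fields have characteristic $p$.
Composita are taken in a fixed algebraic closure.

\subsection{Ample fields}

We need only one result from the theory of ample fields.

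\begin{prop}[Pop \cite{Pop}; see also \cite{BF}, Proposition 2.2]\label{alg}
Every algebraic extension of an ample field is ample.
\end{prop}

It will be used as follows. Let $M/F$ be a Galois extension and $F'/F$ an
algebraic extension, not necessarily separable. Then $MF'/F'$ is Galois, and its
group is a closed subgroup of $\Gal(M/F)$. If $MF'$ is not ample, then neither
is any field between $M$ and $MF'$.

\subsection{Additive curves}

An {\it additive curve} over a field $K$ is a closed subgroup scheme of some
$\ga^n$ which is smooth of dimension one over $K$.

\begin{lemma}\label{smooth}
Let $f_1,\dots,f_m\in K[x_0,\dots,x_m]$ be linear combinations of the monomials
$x_l^{p^a}$ with $a\geq1$. Then the equations
$$x_{i-1}=f_i(x_0,\dots,x_m)\qquad(1\leq i\leq m)$$
define an additive curve over $K$.
\end{lemma}

\begin{proof}
The equations are additive, so they define a subgroup scheme of $\ga^{m+1}$. The
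Jacobian matrix of the polynomials $x_{i-1}-f_i$ with respect to
$x_0,\dots,x_{m-1}$ is the identity. Hence $x_m$ defines an \'etale morphism from
this subgroup to the affine line.
\end{proof}

\begin{lemma}\label{witness}
If there is an additive curve $U$ over $K$ with $U(K)=0$, then $K$ is not ample.
\end{lemma}

\begin{proof}
The identity component of $U$ is a smooth geometrically integral curve with
exactly one rational point.
\end{proof}

\begin{lemma}\label{pgroup}
Let $U$ be an additive curve over $K$, and let $L/K$ be a finite Galois
extension of $p$-power degree. If $U(K)=0$, then $U(L)=0$.
\end{lemma}

\begin{proof}
The conjugates of a non-zero point of $U(L)$ span a non-zero finite
$\F_p$-vector space, on which the $p$-group $\Gal(L/K)$ acts linearly. The number
of fixed vectors is divisible by $p$, so there is a non-zero one. It lies in
$U(K)$.
\end{proof}

\section{The curve $U$}\label{construction}

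From here until the end of \S\ref{primetop}, the field $k$ is {\it algebraically
closed}, and $F$ is a function field {\it in one variable} over $k$. All places
are trivial on $k$. We fix an integer $e\geq1$ prime to $p$; the value $e=1$
suffices for the main theorem.

\medskip
By the Riemann--Roch theorem, there is a non-constant $t\in F$ all of whose poles
are simple. It is not a $p$-th power, hence there is a unique $k$-derivation $D$
of $F$ with $Dt=1$. This derivation extends uniquely to every finite separable
extension $L$ of $F$. By uniqueness, it commutes with the $F$-automorphisms
of $L$.

\medskip
For a place $P$ of $F$ with uniformizer $h$, set
$$n_P=1+\ord_P(dt/dh).$$
We have $n_P=-1$ if $P$ is a pole of $t$, and $n_P=1$ for almost all $P$. Set
$N=\max_P n_P$, and choose a power $q$ of $p$ such that
\begin{equation}\label{q}
q-1\geq(p+2)eN.
\end{equation}
Let $U\subset\ga^3$ be defined by
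\begin{equation}\label{U}
y^p=x+tx^p,\qquad z^p=y+tx^q.
\end{equation}
By Lemma \ref{smooth}, this is an additive curve over $F$. If $L/F$ is finite and
separable and $(x,y,z)\in U(L)$, then applying $D$ to (\ref{U}) gives
\begin{equation}\label{ode}
Dx=-x^p,\qquad Dy=-x^q.
\end{equation}

\section{Local estimates}

In this section, $L/F$ is a finite separable extension, $P$ is a place of $F$,
and $w$ is a valuation of $L$ whose restriction to $F$ is $\ord_P$. Thus
$w(L^\times)=\frac1{e_w}\Z$, where $e_w$ is the ramification index. We assume
that {\it $e_w$ is prime to $p$}. The point is that the bounds below do not
depend on $e_w$.

\begin{lemma}\label{derivative}
For all $f\in L$, we have $w(Df)\geq w(f)-n_P$.
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer of $w$, and set $\theta=\pi\,d/d\pi$. Expansion in
$k((\pi))$ shows that $w(\theta f)\geq w(f)$ for all $f\in L$, and that
$w(\theta u)>0$ if $w(u)=0$.

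Let $h$ be a uniformizer of $P$, and write $h=u\pi^{e_w}$ with $w(u)=0$. Then
$\theta h=h\,(e_w+\theta u/u)$. Since $e_w\neq0$ in $k$, we obtain
$w(\theta h)=w(h)=1$. From $\theta t=(dt/dh)\,\theta h$ we get
$w(\theta t)=n_P$. As $Df=\theta f/\theta t$, the lemma follows.
\end{proof}

\begin{prop}\label{poles}
Let $(x,y,z)\in U(L)$. Then

\smallskip
{\rm (i)} if $P$ is a pole of $t$, we have $w(x)>0$;

\smallskip
{\rm (ii)} for any $P$, we have $e\,w(x)\geq-\dfrac1{p+2}$.
\end{prop}

\begin{proof}
We may assume that $x\neq0$. If $P$ is a pole of $t$, then $n_P=-1$, and
(\ref{ode}) and Lemma \ref{derivative} give
$$p\,w(x)=w(Dx)\geq w(x)+1.$$
This proves (i).

For (ii), we may therefore assume that $w(t)\geq0$ and $w(x)<0$. The first
equation of (\ref{U}) gives $w(y^p)\geq p\,w(x)$, that is, $w(y)\geq w(x)$. Using
(\ref{ode}) and Lemma \ref{derivative} again, we find
$$q\,w(x)=w(Dy)\geq w(y)-n_P\geq w(x)-N.$$
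Hence $w(x)\geq-N/(q-1)$, and we conclude by (\ref{q}).
\end{proof}

\section{Periodic sequences}

The following elementary lemma provides the compensation between zeros and poles.

\begin{lemma}\label{periodic}
Let $r\geq1$, and let $(\gamma_j)_{j\in\Z/r\Z}$ be real numbers such that
$$\gamma_{j+1}-p\gamma_j\in\Z\quad\text{and}\quad\gamma_j\geq-\frac1{p+2}$$
for all $j$. Then $\sum_j\gamma_j\geq0$.
\end{lemma}

\begin{proof}
Set $\sigma=1/(p+2)$. Let $J$ be the set of indices $j$ with $\gamma_j<0$, and
set $S=\sum_{j\in J}\gamma_j$. If $j\in J$, the integer $\gamma_{j+1}-p\gamma_j$
cannot be negative, for then we would have $\gamma_{j+1}<-1$. Write
$J=J_0\sqcup J_1$, where this integer is zero on $J_0$ and positive on $J_1$.

\medskip
If $j\in J_0$, then $j+1\in J$. The map $j\mapsto j+1$ is injective and all terms
of $S$ are negative, hence
$$p\sum_{j\in J_0}\gamma_j=\sum_{j\in J_0}\gamma_{j+1}\geq S.$$
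It follows that $S\geq S/p-\sigma|J_1|$, and therefore
$$S\geq-\frac p{p-1}\,\sigma|J_1|\geq-2\sigma|J_1|.$$

If $j\in J_1$, then $\gamma_{j+1}\geq1-p\sigma=2\sigma$. So the sum of the
non-negative terms of the sequence is at least $2\sigma|J_1|$. Adding the two
estimates proves the lemma.
\end{proof}

\section{Abelian extensions}

Our aim is to prove the following theorem.

\begin{theo}\label{main}
Let $F$ be a function field over an arbitrary field of characteristic $p$. Let
$M/F$ be a Galois extension such that the closed commutator subgroup of
$\Gal(M/F)$ is a pro-$p$ group. Then no finite extension of $M$ is ample. In
particular, $F^{\ab}$ is not ample.
\end{theo}

\subsection{The case of degree prime to $p$}\label{primetop}

Let $k$, $F$, $e$, $t$ and $U$ be as in Section \ref{construction}.

\begin{prop}\label{key}
Let $E/F$ be a finite separable extension whose ramification indices all divide
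$e$. Let $L/E$ be a finite abelian extension of degree prime to $p$. Then
$U(L)=0$.
\end{prop}

\begin{proof}
Let $(x,y,z)\in U(L)$. If $x=0$, then (\ref{U}) gives $y=z=0$. Suppose that
$x\neq0$.

\medskip
Set $G=\Gal(L/E)$. Since $|G|$ is prime to $p$ and $k$ is algebraically closed,
$L$ is the direct sum of the eigenspaces
$$L_\chi=\{f\in L\ |\ g(f)=\chi(g)f\ \text{for all}\ g\in G\},\qquad
\chi\in\Hom(G,k^\times).$$
The component of $x$ in $L_\chi$ is
\begin{equation}\label{component}
x_\chi=\frac1{|G|}\sum_{g\in G}\chi(g)^{-1}g(x).
\end{equation}
The derivation $D$ is $k$-linear and commutes with $G$, so it preserves each
$L_\chi$. We have $x^p=\sum_\chi x_\chi^p$ with $x_\chi^p\in L_{\chi^p}$, and
$\chi\mapsto\chi^p$ is a permutation of $\Hom(G,k^\times)$. Comparing components
in the equation $Dx=-x^p$, we obtain
\begin{equation}\label{chain}
D(x_{\chi^p})=-x_\chi^p\quad\text{for all }\chi.
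\end{equation}

Choose $\chi$ with $x_\chi\neq0$, and $r\geq1$ with $\chi^{p^r}=\chi$. For
$j\in\Z/r\Z$, let $x_j$ be the component of $x$ belonging to $\chi^{p^j}$. By
(\ref{chain}), if $x_j\neq0$ then $x_{j+1}\neq0$. Hence all the $x_j$ are
non-zero, and so is
$$f=\prod_{j\in\Z/r\Z}x_j.$$
Moreover, $x_{j+1}$ and $x_j^p$ lie in the same eigenspace, so that
\begin{equation}\label{ratio}
x_{j+1}/x_j^p\in E^\times.
\end{equation}

Let $P$ be a place of $F$, and let $w$ be an extension of $\ord_P$ to $L$. Its
ramification index divides $e|G|$, hence is prime to $p$. Set
$\gamma_j=e\,w(x_j)$. Since $w(E^\times)\subset\frac1e\Z$, relation
(\ref{ratio}) shows that $\gamma_{j+1}-p\gamma_j\in\Z$.

Every $g(x)$ is the first coordinate of a point of $U(L)$, so Proposition
\ref{poles} applies to it. By (\ref{component}), each $x_j$ is a $k$-linear
combination of the $g(x)$, and therefore satisfies the same bounds. Part (ii) of
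that proposition gives $\gamma_j\geq-1/(p+2)$. By Lemma \ref{periodic}, we have
$$e\,w(f)=\sum_j\gamma_j\geq0.$$
If $P$ is a pole of $t$, then part (i) gives $w(x_j)>0$ for all $j$, hence
$w(f)>0$.

\medskip
Thus the non-zero function $f\in L$ has at least one zero and no pole. This is
impossible.
\end{proof}

\subsection{The general case}

\begin{prop}\label{infinite}
Let $k$, $F$, $e$ and $U$ be as in Section \ref{construction}. Let $E/F$ be a
separable algebraic extension, and assume that the ramification indices of all
its finite subextensions divide $e$. Let $M/E$ be a Galois extension such that
the closed commutator subgroup of $\Gal(M/E)$ is a pro-$p$ group. Then $U(M)=0$,
and $M$ is not ample.
\end{prop}

\begin{proof}
A point of $U(M)$ is defined over a finite Galois subextension $E(\alpha)$ of
$M/E$. Write the coordinates of the point and the conjugates of $\alpha$ as
polynomials in $\alpha$ over $E$. Let $E_0$ be generated over $F$ by their
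coefficients and those of the minimal polynomial of $\alpha$ over $E$. Then
$E_0/F$ is finite, the point is defined over $L=E_0(\alpha)$, and $L/E_0$ is
Galois with group $G\simeq\Gal(E(\alpha)/E)$.

The commutator subgroup of $G$ is a $p$-group. Hence $G$ has a normal Sylow
$p$-subgroup $H$, and $G/H$ is abelian of order prime to $p$. Proposition
\ref{key} gives $U(L^H)=0$, and Lemma \ref{pgroup} gives $U(L)=0$. This shows
that $U(M)=0$, and we conclude by Lemma \ref{witness}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k_0$ be the ground field of $F$, and let $s_1,\dots,s_n$ be a transcendence
basis of $F/k_0$. Let $k$ be the algebraic closure of $k_0(s_1,\dots,s_{n-1})$.
A finite extension of $M$ has the form $MF_1$ with $F_1/F$ finite. The field
$F'=F_1k$ is algebraic over $F$, and is a function field in one variable over
$k$.

The group $\Gal(MF'/F')$ is a closed subgroup of $\Gal(M/F)$, so its closed
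commutator subgroup is pro-$p$. We apply Proposition \ref{infinite} to $F'$, with
$E=F'$ and $e=1$, and find that $MF'$ is not ample. By Proposition \ref{alg},
neither is $MF_1$.
\end{proof}

For global fields, the curve can be defined over the field itself.

\begin{coro}\label{global}
Let $F$ be a global field of characteristic $p$. There is an additive curve $U$
over $F$ such that $U(F^{\ab})=0$.
\end{coro}

\begin{proof}
Let $P$ be a place of $F$ whose degree exceeds the genus. By the Riemann--Roch
theorem, there is a $t\in F$ with polar divisor $P$. The extension
$F'=F\overline{\F}_p$ of $F$ is unramified, so the poles of $t$ in $F'$ are
simple. The curve (\ref{U}) attached to $F'$, $t$ and $e=1$ is defined over $F$.
Since $F^{\ab}F'/F'$ is abelian, Proposition \ref{infinite} applies.
\end{proof}

If $F=\F_p(t)$, then $N=1$, and $q=p^3$ satisfies (\ref{q}) with $e=1$. This is
the example of the introduction.

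\medskip
Allowing $e>1$ lets us pass from characters to representations of any fixed
dimension.

\begin{coro}\label{jordan}
Let $F$ be a function field of characteristic $p$, and let $d\geq1$. Let $M$ be
the compositum of all finite Galois extensions of $F$ whose group has order prime
to $p$ and embeds in $\mathrm{GL}_d(\mathbb{C})$. Then $M$ is not ample.
\end{coro}

\begin{proof}
The condition on the groups passes to subgroups. As in the proof of Theorem
\ref{main}, we may thus assume that $F$ is a function field in one variable over
an algebraically closed field. By Jordan's theorem, there is an integer $c$ such
that every finite subgroup of $\mathrm{GL}_d(\mathbb{C})$ has a normal abelian
subgroup of index at most $c$.

Let $E$ be the compositum of all Galois extensions of $F$ whose degree is at most
$c$ and prime to $p$. Then $ME/E$ is abelian. The group $\Gal(E/F)$ is killed by
the prime-to-$p$ part $e$ of $c!$. The inertia groups in its finite quotients
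are tame, hence cyclic, so their orders divide $e$. We conclude by Propositions
\ref{infinite} and \ref{alg}.
\end{proof}

\section{Radical extensions}

In two or more variables, the residue fields of divisors are themselves
imperfect. We use this to exclude poles altogether, and obtain the following
result.

\begin{theo}\label{main2}
Let $F$ be a function field of transcendence degree at least two over a field $k$
of characteristic $p$. Let $M/F$ be a Galois extension whose group has a normal
Sylow $p$-subgroup. Then no finite extension of $M$ is ample. In particular,
$F(p')$ is not ample.
\end{theo}

\subsection{The case of degree prime to $p$}

Assume that $k$ is algebraically closed, and that $F/k$ has transcendence degree
at least two. Let $X\subset\mathbb{P}^m_k$ be a normal projective variety with
function field $F$, not contained in a hyperplane. Let $T_0,\dots,T_m$ be the
homogeneous coordinates, and set $t_i=T_i/T_0\in F^\times$. Define
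$V\subset\ga^{m+1}$ by
\begin{equation}\label{V}
x_i^p-x_{i-1}=t_ix_0^p\qquad(1\leq i\leq m).
\end{equation}
By Lemma \ref{smooth}, this is an additive curve over $F$.

\begin{prop}\label{key2}
If $L/F$ is a finite Galois extension of degree prime to $p$, then $V(L)=0$.
\end{prop}

\begin{proof}
Let $(x_0,\dots,x_m)\in V(L)$. Set $y_0=x_0^p$, and $y_i=x_i^p-x_{i-1}$ for
$i\geq1$. Then $y_i=t_iy_0$ for all $i$, hence
\begin{equation}\label{proportional}
y_i=(t_i/t_l)\,y_l\qquad(0\leq i,l\leq m).
\end{equation}

Let $Y$ be the normalization of $X$ in $L$, and let $w$ be the valuation of a
prime divisor of $Y$, with residue field $\kappa(w)$. Since $Y\to X$ is finite,
this divisor lies over a prime divisor $Z$ of $X$. As $L/F$ is Galois, the degree
$[\kappa(w):k(Z)]$ divides $[L:F]$. In particular, $\kappa(w)/k(Z)$ is separable.

\medskip
We claim that $w(x_i)\geq0$ for all $i$. Choose $a$ with $w(x_a)$ minimal, and
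suppose that $w(x_a)<0$. Let $\xi_i\in\kappa(w)$ be the residue of $x_i/x_a$. For
$i\geq1$ we have
$$w(x_{i-1})\geq w(x_a)>p\,w(x_a).$$
Therefore $y_i/x_a^p$ has residue $\xi_i^p$, for all $i\geq0$.

Choose $l$ such that $T_l$ does not vanish identically on $Z$, and let
$\tau_i\in k(Z)$ be the restriction of $t_i/t_l$ to $Z$. The $\tau_i$ generate
$k(Z)$ over $k$. Dividing (\ref{proportional}) by $x_a^p$ and taking residues, we
get
$$\xi_i^p=\tau_i\,\xi_l^p\qquad(0\leq i\leq m).$$
Since $\xi_a=1$, we have $\xi_l\neq0$. So every $\tau_i$ is a $p$-th power in
$\kappa(w)$, and hence in $k(Z)$, by separability. It follows that $k(Z)$ is
perfect. But $k(Z)$ is a function field over $k$ of transcendence degree
$\dim X-1\geq1$, and such a field is not perfect. The claim is proved.

\medskip
The functions $x_i$ have no poles on the normal projective variety $Y$, so they
lie in $k$. By (\ref{V}), we then have $t_ix_0^p\in k$ for all $i$. Some $t_i$ is
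non-constant, hence $x_0=0$. Now (\ref{V}) gives $x_1=0,\dots,x_m=0$ in turn.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $F_1/F$ be a finite extension, and set $F'=F_1\overline k$. The hypothesis on
the Galois group passes to closed subgroups. By Proposition \ref{alg}, we may
replace $M/F$ by $MF'/F'$. It is thus enough to show that $M$ is not ample when
$k$ is algebraically closed.

Let $L/F$ be a finite Galois subextension of $M/F$. Its group has a normal Sylow
$p$-subgroup $H$. We have $V(L^H)=0$ by Proposition \ref{key2}, hence $V(L)=0$ by
Lemma \ref{pgroup}. Therefore $V(M)=0$, and Lemma \ref{witness} applies.
\end{proof}

\begin{coro}\label{radical}
Let $F$ be a function field in at least two variables over an algebraically
closed field of characteristic $p$, and set $K=F(p')$. Then
$K^\times=K^{\times n}$ for all $n$ prime to $p$, and no finite extension of $K$
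is ample.
\end{coro}

\begin{proof}
The second assertion is contained in Theorem \ref{main2}. Let $a\in K^\times$,
and let $L/F$ be a finite Galois subextension of $K/F$ containing $a$. Let $L'$
be obtained by adjoining to $L$ the $n$-th roots of all the conjugates of $a$
over $F$. Then $L'/F$ is Galois. Since $F$ contains the $n$-th roots of unity,
$[L':L]$ divides a power of $n$. Hence $[L':F]$ is prime to $p$, and
$L'\subset K$.
\end{proof}

\begin{remark}
Over a perfect field, the identity component of an additive curve is isomorphic
to $\ga$. So $U$ and $V$ acquire infinitely many points over the perfect closure
of $F$. For this reason, the restriction on $n$ in Corollary \ref{radical} cannot
be removed by means of additive curves.
\end{remark}

\begin{example}
Let $F=\overline{\F}_p(s,t)$, and take $X=\mathbb{P}^2$. Then $V$ is the smooth
curve
$$y^p-x=sx^p,\qquad z^p-y=tx^p.$$
By Proposition \ref{key2} and Corollary \ref{radical}, the origin is its only
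point that can be obtained from $F$ by field operations and repeated extraction
of roots of order prime to $p$.

If $\ell\neq p$ is a prime, every element of $K=F(p')$ is an $\ell$-th power.
Hence $K$ is an infinite field that is neither ample nor Hilbertian; compare
\cite{BF}, \S\S 2.2 and 6.2.
\end{example}

\end{document}
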